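# Onn's conjecture holds for large primes and fails in general

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathbf G$ be an affine group scheme of finite type over $\mathbb Z$, and let $O$ be a compact discrete valuation ring of residue characteristic $p$. We prove that the character degrees of $\mathbf G(O/\pi^r)$, with multiplicities, depend only on $r$ and the residue field once $p$ exceeds a bound that is independent of $r$. Consequently, representation zeta functions of groups such as $\mathrm{SL}_n(\mathbb F_q[[t]])$ are virtually rational in large characteristic. We also prove Onn's conjecture on automorphism groups of finite $O$-modules for $p$ large relative to the rank. Without that restriction, we show that the conjecture is false over every finite residue field of odd characteristic.

## 1. Introduction

Throughout, $O$ and $O'$ are compact discrete valuation rings with the same residue field $k=\mathbb F_q$, of characteristic $p$. We write $\pi$ for a uniformiser and put $O_r=O/\pi^r$. The ring of Witt vectors of $k$ is $W$.

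Stasinski [St] developed the structure theory of Greenberg transforms of reductive group schemes in order to study representations of the finite groups $\mathbf G(O_r)$. A basic question about these representations is whether their dimensions depend on $O$ or only on $k$. Recall that two finite groups have isomorphic complex group algebras exactly when they have the same character degrees with the same multiplicities. For a partition $\lambda$, put $G_\lambda(O)=\operatorname{Aut}_O(\bigoplus_i O_{\lambda_i})$. Thus $G_{(r^n)}(O)=\mathrm{GL}_n(O_r)$.

**Conjecture** (Onn [On, Conjecture 1.3, weak version]). The algebra $\mathbb C[G_\lambda(O)]$ depends only on $\lambda$ and $q$.

### Previous results

Independence of $O$ was known in the following cases:

- partitions with two parts [On];
- length $r=2$, for $\mathrm{GL}_n$ [Si] and for reductive groups in very good characteristic [SV];
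- $\mathrm{GL}_3$, $\mathrm{SL}_3$ and their unitary forms, for $p>3$ [AKOV2, OPS];
- general $\mathbf G$, comparing $W$ with $k[[t]]$, for $p$ larger than a bound depending on both $\mathbf G$ **and $r$** (Hadas [H]).

For a given $p$, Hadas's theorem need cover only finitely many levels, so it does not determine the zeta function $\zeta_{\mathbf G(O)}(z)=\sum_\chi\chi(1)^{-z}$. Aizenbud and Avni [AA] transferred individual even values of this function, with a bound on $p$ depending on the value. In characteristic zero, Jaikin-Zapirain [J] proved that it is virtually rational. Stasinski and Zordan [SZ] ask whether this holds in positive characteristic.

Dependence on $O$ is known for $\mathrm{SL}_2$ at $p=2$ [HS], which lies outside Onn's conjecture.

### New results

**Theorem A.**

1. Let $\mathbf G$ be an affine group scheme of finite type over $\mathbb Z$. There is $p_0(\mathbf G)$ such that, if $p>p_0$, then $\mathbb C[\mathbf G(O_r)]\cong\mathbb C[\mathbf G(O'_r)]$ for **all** $r$.
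2. There is $p_0(n)$ such that, if $p>p_0$, then $\mathbb C[G_\lambda(O)]\cong\mathbb C[G_\lambda(O')]$ for **all** $\lambda$ with at most $n$ parts.
3. There is $p_0(n)$ with the following property. Let $p>p_0$, and let $\mathbf G/O$ and $\mathbf G'/O'$ be reductive group schemes of relative dimension at most $n$ with isomorphic special fibres. Then $\mathbb C[\mathbf G(O_r)]\cong\mathbb C[\mathbf G'(O'_r)]$ for all $r$.

There is no restriction on the characteristic or the ramification of $O$ and $O'$.

**Theorem B.** Let $\mathbf G$ be as in Theorem A(1), and let $p$ be large in terms of $\mathbf G$.

1. Suppose that $\operatorname{Lie}\mathbf G_{\mathbb Q}$ is perfect. Then $\zeta_{\mathbf G(O)}=\zeta_{\mathbf G(W)}$. In particular, $\zeta_{\mathbf G(\mathbb F_q[[t]])}(z)$ is virtually rational: it is a finite sum $\sum_i n_i^{-z}f_i(p^{-z})$ with $n_i\in\mathbb N$ and $f_i\in\mathbb Q(T)$.
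2. For all $O$ and $r$, the irreducible characters of $\ker(\mathbf G(O_r)\to\mathbf G(k))$ have $q$-power degrees. Put $\mathfrak g=\operatorname{Lie}\mathbf G_O$. The number of degree $q^j$ is $q^{-2j}$ times the number of additive characters $\omega$ of $\pi\mathfrak g/\pi^r\mathfrak g$ for which the radical of $\omega([\cdot,\cdot])$ has index $q^{2j}$.

Part (2) says that Kirillov's counting formula remains true in positive characteristic, where there is no exponential map.

**Theorem C.** For every odd $q$ there are $n$ and $N$ such that, for $\lambda=(6^N,4^n,2^n)$,
$$\mathbb C[G_\lambda(W)]\not\cong\mathbb C[G_\lambda(\mathbb F_q[[t]])].$$

So Onn's conjecture is false, and the bound in Theorem A(2) must tend to infinity with $n$. Our bounds $p_0$ are not explicit. We do not decide the special case $\lambda=(r^n)$ at small primes.

### Method

We follow [AA] in combining Frobenius's commutator formula with motivic integration, and [H] in recovering degrees from finitely many moments by Descartes' rule of signs. The obstacle is that the number of distinct degrees grows with $r$.

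The new step is to work pointwise on the group. Over $W$, we show that boundedly many convolution powers of the commutator measure determine the values of all its spectral projectors on the congruence kernel. The projectors therefore factor through one definable map to the residue field and the value group. Along that map they can be carried to any other ring.

Theorem C is proved independently, in Section 6.

## 2. Definable volumes

"Definable" means definable by a formula of the Denef–Pas language, independent of $O$. The language has sorts for the valued field, the residue field and the value group. It has the maps $\operatorname{ord}$ and $\operatorname{ac}$, with $\operatorname{ac}\pi=1$, and constants $\mathbb Z[[t]]$, with $t\mapsto\pi$. "Large $p$" means larger than a bound depending only on the formulas involved.

Put $\operatorname{rv}(a)=(\operatorname{ord}a,\operatorname{ac}a)\in\mathbb Z\times k$ for $a\ne0$, and $\operatorname{rv}(0)=(0,0)$. A *signature* is a map
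$$\sigma(x)=(\operatorname{rv}P_1(x),\dots,\operatorname{rv}P_l(x))$$
given by fixed polynomials $P_i$ over $\mathbb Z[[t]]$. Here $x$ is a tuple from $O$. The letter $w$ denotes a tuple from $k$ and $\mathbb Z$. A *volume function* is a function $v(x,w)=\operatorname{vol}X_{x,w}$, where $X_{x,w}\subset O^d$ is a definable family.

We use two standard theorems.

**(QE)** (Pas [P], with compactness.) Given a formula in $(x,w)$, there is a signature $\sigma$ with the following property. In all complete discretely valued fields of large residue characteristic, the formula is equivalent to a fixed finite disjunction of formulas $\alpha\wedge\beta$. Here $\alpha$ is a ring formula in the residue field components of $(\sigma(x),w)$, and $\beta$ is a Presburger formula in the integer components.

**(Int)** (Cluckers–Loeser [CL]; see also [CGH].) For large $p$, a volume function is given by a fixed finite sum
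$$v(x,w)=\sum_i c_i(q)\,\#Y_{i,x,w}\;q^{\alpha_i(x,w)}\prod_l\beta_{il}(x,w).$$
Here the $c_i$ are rational functions, the $Y_{i,x,w}\subset k^{d_i}$ are definable, and the $\alpha_i,\beta_{il}$ are definable integer-valued functions.

**Lemma 2.1.**

(a) Given finitely many formulas and volume functions in $(x,w)$, there is a signature $\sigma$ such that, for large $p$, their values depend only on $k$, $\sigma(x)$ and $w$. In particular, they do not otherwise depend on $O$. We say that $\sigma$ *controls* them.

(b) Given a signature $\sigma(s,h)$, there is a signature $\sigma_0(s)$ such that, for large $p$, the set of values of $h\mapsto\sigma(s,h)$ depends only on $k$ and $\sigma_0(s)$. In particular, the image of a signature depends only on $k$.

*Proof.* For (a), apply (QE) to the given formulas, to the sets $Y_i$, and to the graphs of $\alpha_i$ and $\beta_{il}$. For (b), apply (a) to the formula $\exists h\,(\sigma(s,h)=w)$. ∎

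**Lemma 2.2.** Let $v(y,j)$ be a volume function, with $j\in\mathbb Z$ and $y$ a tuple of any sorts. There are a constant $B$ and nonzero polynomials $D_q\in\mathbb Q[T]$ with the following property. For large $p$ and every $y$ such that $v(y,\cdot)$ has finite support,
$$D_q(T)\sum_j v(y,j)T^j$$
has at most $B$ nonzero terms.

*Proof.* Apply (Int), (QE) and Presburger quantifier elimination. They give integers $e,M$ and a finite set $\mathcal B\subset e^{-1}\mathbb Z$, independent of $O$ and $y$, as follows. For each $y$, we can cut $\mathbb Z$ into at most $M$ intervals so that, on each congruence class modulo $e$ in each interval:

- the numbers $\#Y_i$ are constant;
- the $\beta_{il}$ are affine in $j$;
- the $\alpha_i$ are affine in $j$, with slopes in $\mathcal B$.

After increasing $M$, the function $v(y,j)$ is on each such piece a linear combination of the functions $j^aq^{bj}$ with $a<M$ and $b\in\mathcal B$. Take
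$$D_q=\prod_{b\in\mathcal B}(1-q^{be}T^e)^M.$$
The coefficient of $T^j$ in the product vanishes whenever $[j-\deg D_q,\,j]$ lies in one interval. So $B=M\deg D_q$ works. ∎

## 3. Groups over the Witt ring

Fix a closed subscheme $S$ of an affine space over $\mathbb Z$, and a closed subgroup scheme $\mathbf G\subset\mathrm{GL}_{m,S}$ that is smooth over $S$. All bounds in this section depend only on these data.

Let $F=W[1/p]$ and $\breve W=W(\bar k)$. Let $\psi$ be a character of $F/W$ that is nontrivial on $p^{-1}W/W$. For $s\in S(W)$, the Lie algebra $\mathfrak g$ of $\mathbf G_s$ is a direct summand of $M_m(W)$.

**Lemma 3.1.** Let $p>4m+1$. Let $U\le\mathbf G_s(\bar k)$ be a Frobenius-stable unipotent subgroup such that $\log U$ is a $\bar k$-Lie subalgebra of $\mathfrak g\otimes\bar k$. Let $P\le\mathbf G_s(W)$ and $\breve P\le\mathbf G_s(\breve W)$ be the preimages of $U$. Let $\mathfrak p\subset\mathfrak g$ be the preimage of $\log U$.

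(a) We have $P=\exp\mathfrak p$. The irreducible characters of $P$ correspond bijectively to the $P$-orbits $\Omega$ in $\operatorname{Hom}_W(\mathfrak p,F/W)$, by
$$\theta_\Omega(\exp Y)=|\Omega|^{-1/2}\sum_{\xi\in\Omega}\psi(\xi(Y)).$$

(b) For $\xi\in\Omega$ we have $|\Omega|=[\mathfrak p:\mathfrak r_\xi]$, where $\mathfrak r_\xi$ is the radical of $\xi([\cdot,\cdot])$. The degree $\theta_\Omega(1)$ is a power of $q$.

(c) Two elements of $\operatorname{Hom}_W(\mathfrak p,F/W)$ that become $\breve P$-conjugate over $\breve W$ are $P$-conjugate.

*Proof.* (a) The group $U$ fixes a complete flag over $k$. Let $J\subset M_m(W)$ be the radical of the corresponding Iwahori order, so that $J^m\subset pM_m(W)$.

Since $v_p(n!)\le(n-1)/(p-1)$, the series $\exp$ and $\log$ are inverse bijections between $J^i$ and $1+J^i$. They reduce modulo $p$ to the truncated series, and $\exp Y\equiv1+Y \pmod{J^{i+1}}$ for $Y\in J^i$. For $Y\in J$, the conditions $Y\in\mathfrak g$ and $\exp Y\in\mathbf G_s(W)$ are equivalent, since each says that the analytic curve $u\mapsto\exp(uY)$ lies in $\mathbf G_s$. Hence $P=\exp\mathfrak p$. The same holds over $\breve W$.

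The pro-$p$ group $P$ is finitely generated and torsion-free. Moreover
$$\gamma_{p-2}(P)\subset\gamma_{2m}(P)\subset\exp(p^2\mathfrak g)\subset P^p.$$
Such groups are saturable [GS1], and the Lie lattice of $P$ is $\mathfrak p$. The character formula is the orbit method for these groups [GS2, Theorem 5.2].

(b) For $Y\in\mathfrak p$ we have $(\operatorname{ad}Y)^{2m}\mathfrak p\subset p^2\mathfrak g\subset p\mathfrak p$. So $(e^{\operatorname{ad}Y}-1)/\operatorname{ad}Y$ is an automorphism of $\mathfrak p$, and the stabiliser of $\xi$ is $\exp\mathfrak r_\xi$. Filtering by the $J^i$ gives $[P:\exp\mathfrak r_\xi]=[\mathfrak p:\mathfrak r_\xi]$. The $W$-module $\mathfrak p/\mathfrak r_\xi$ carries a nondegenerate alternating form, so it has even length.

(c) In the same way, the stabiliser of $\xi$ in $\breve P$ is $\exp(\mathfrak r_\xi\otimes\breve W)$. Its graded pieces for the $J$-adic filtration are finite-dimensional $\bar k$-vector spaces with bijective semilinear Frobenius. By successive approximation, the Lang map $x\mapsto x^{-1}\mathrm{Fr}(x)$ of this stabiliser is onto. If $g\xi$ is defined over $W$, write $g^{-1}\mathrm{Fr}(g)=x^{-1}\mathrm{Fr}(x)$ with $x$ in the stabiliser. Then $gx^{-1}\in P$ and $gx^{-1}\xi=g\xi$. ∎

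The next proof adapts the Clifford-theoretic descent of [AKOV1] and [H].

**Proposition 3.2.** There is $C$ such that, for large $p$ and each $s\in S(W)$, the irreducible character degrees of $\mathbf G_s(W)$ lie in at most $C$ cosets of $q^{\mathbb Z}$ in $\mathbb Q^\times$.

*Proof.* Call a collection of subgroups $H\le\mathrm{GL}_m(\bar k)$, with $k$ varying, *bounded* if finitely many ring formulas with parameters define all its members. These subgroups are constructible, hence closed, and they have boundedly many components.

The largest normal unipotent subgroup $U$ of $H$ is uniformly definable. Indeed, $u\in U$ if and only if $(u_1-1)\cdots(u_m-1)=0$ for all $H$-conjugates $u_i$ of $u$. In characteristic zero, $\log U=\operatorname{Lie}U$. By compactness this also holds for large $p$. Then $U$ is connected and $H^\circ/U$ is reductive.

*Descent.* Let $H\le\mathbf G_s(\bar k)$ be a Frobenius-stable member of a bounded collection. Write $\tilde H$ for its preimage in $\mathbf G_s(W)$. Let $U$ be as above, and let $P$ be as in Lemma 3.1. Take $\chi\in\operatorname{Irr}\tilde H$, lying over the character $\theta$ of $P$ attached to the orbit of $\xi$. Let $H'$ be the reduction of
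$$\{h\in\mathbf G_s(\breve W):\ \bar h\in H,\ h\xi\in\breve P\xi\}.$$
By Lemma 3.1(c), $\tilde H'$ is the inertia group of $\theta$. So $\chi$ is induced from an irreducible character of $\tilde H'$ lying over $\theta$.

We can write $\xi(Y)=\operatorname{tr}(ZY)\bmod W$ with $Z\in M_m(F)$. Thus $H'$ is defined over $\breve W$ by one of finitely many Denef–Pas formulas with parameters. By (QE), the groups $H'$ form a bounded collection.

Start with $H=\mathbf G_s(\bar k)$, and repeat until $\dim H'=\dim H$. This takes at most $m^2+1$ steps. Hence every $\chi\in\operatorname{Irr}\mathbf G_s(W)$ is induced from some $\chi'\in\operatorname{Irr}\tilde H$, where:

- $H$ lies in a fixed bounded collection;
- $H$ has a connected unipotent normal subgroup $U$ such that $L=H/U$ has reductive identity component;
- $\chi'$ lies over an $\tilde H$-invariant character $\theta$ of $P$, and $\theta(1)$ is a power of $q$.

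*The reductive step.* We have $\tilde H/P=L(k)$. Let $L_{\rm sc}$ be the simply connected cover of the derived group of $L^\circ$, and let $T$ be the connected centre of $L^\circ$. The image $L_1$ of $L_{\rm sc}(k)\times T(k)$ is normal and of bounded index in $L(k)$.

By Clifford theory, $\chi'(1)/\theta(1)$ is a bounded integer times the degree of an irreducible projective representation of $L_1$. The cohomology class of this projective representation has $p$-power order, because $P$ is a pro-$p$ group [I, Corollary 8.16 and Chapter 11].

For $p\ge5$, the group $L_{\rm sc}(k)$ is perfect and has trivial Schur multiplier [GLS, §6.1]. The group $T(k)$ is abelian of order prime to $p$. So the class becomes trivial on their product, and the projective degree is an ordinary degree $\tau(1)$ of $L_{\rm sc}(k)$.

For given $q$ there are boundedly many such degrees. Indeed, if $\mathcal W$ is the Weyl group, then [DL, 7.5] gives
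$$\tau(1)=|\mathcal W|^{-1}\sum_{w\in\mathcal W}\Big(\sum_\vartheta\langle\tau,R_w^\vartheta\rangle\Big)R_w^1(1).$$
The inner sums are bounded integers by [DL, 6.3 and 6.8].

The order formula for connected reductive groups shows that $|H(k)|$ also takes boundedly many values for given $q$. The proposition follows from $\chi(1)=[\mathbf G_s(k):H(k)]\,\chi'(1)$. ∎

## 4. The transfer theorem

Keep $S$ and $\mathbf G$ as above. Fix integer polynomials $u_1,\dots,u_c$ in the entries of an $m\times m$ matrix. For $s\in S(O)$, $r\ge1$ and $b\in\{0,\dots,r\}^c$, put
$$G=\mathbf G_s(O_r),\qquad N=\ker(G\to\mathbf G_s(k)),$$
$$K=\{h\in G:\ u_i(h)\equiv0\bmod\pi^{b_i}\text{ for all }i\}.$$
Primes denote the same objects for $s'\in S(O')$. Taking the $u_i$ to be the entries of $h-1$, with all $b_i=r$, gives $K=1$.

**Theorem 4.1.** For large $p$ and every $s\in S(O)$, there is $s'\in S(O')$ with the following properties.

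- Corresponding coordinates of $s$ and $s'$ have the same $\operatorname{rv}$.
- For all $r$ and $b$ such that $K$ is a normal subgroup of $G$, the set $K'$ is a normal subgroup of $G'$, and $\mathbb C[G/K]\cong\mathbb C[G'/K']$.

*Proof.* Let $\hat G,\hat N,\hat K$ be the preimages of $G,N,K$ in $\mathrm{GL}_m(O)$. They are open, and definable in terms of $(s,r,b)$. Additive Haar measure on $M_m(O)$ restricts to Haar measure on these groups. So probabilities of definable events in them are quotients of volume functions. We regard functions on $G$ as functions on $\hat G$.

Put
$$E_j=\sum_{\theta\in\operatorname{Irr}N,\ \theta(1)=q^j}\theta(1)\theta,\qquad
\mu_g=\sum_{\theta\in\operatorname{Irr}N}\theta(1)^{1-2g}\theta .$$
By Frobenius's formula, $\mu_g(h)/|N|$ is the probability that a product of $g$ independent random commutators in $N$ equals $h$.

**Step 1. There is a signature $\sigma_1(s,h)$ such that, when $O=W$, every $E_j$ is constant on the fibres of $\sigma_1(s,\cdot)$ in $\hat N$, for all $s$ and $r$.**

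For $Z\in M_m(O)$, put $\xi_Z(Y)=\pi^{-r}\operatorname{tr}(ZY)\bmod O$. The map $Z\mapsto\xi_Z$ is a homomorphism onto the dual of $\pi\mathfrak g/\pi^r\mathfrak g$, which has order $|N|$. Let $q^{2j(Z)}$ be the index in $\pi\mathfrak g$ of the radical of $\xi_Z([\cdot,\cdot])$. The integer $j(Z)$ is definable from $(s,Z,r)$, by quantifying over bases adapted to the two lattices. Define the volume function
$$v(s,Y,r,l,j)=\operatorname{vol}\{Z:\ j(Z)=j,\ \operatorname{ord}\operatorname{tr}(ZY)\ge l\}.$$

Now let $O=W$. Lemma 3.1 with $U=1$ gives, for $Y\in p\mathfrak g$,
$$E_j(\exp Y)=|N|\int_{j(Z)=j}\psi(\xi_Z(Y))\,dZ. \tag{1}$$
The domain is stable under $W^\times$. The average of $\psi(ux)$ over $u\in W^\times$ is $1$, $-1/(q-1)$ or $0$, according as $\operatorname{ord}x\ge0$, $\operatorname{ord}x=-1$ or $\operatorname{ord}x<-1$. Hence
$$E_j(\exp Y)=\frac{|N|}{q-1}\big(q\,v(s,Y,r,r,j)-v(s,Y,r,r-1,j)\big).$$

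Let $B$ and $D_q$ be given by Lemma 2.2 for $v$. For any $h_1,h_2\in\hat N$, the real polynomial
$$D_q(T)\sum_j\big(E_j(h_1)-E_j(h_2)\big)T^j \tag{2}$$
has at most $4B$ nonzero terms.

Choose $\sigma_1$ to control $\mu_g/|N|$ for $1\le g\le4B$. Over $W$ we have $\mu_g=\sum_jq^{-2gj}E_j$. So if $\sigma_1(s,h_1)=\sigma_1(s,h_2)$, then (2) vanishes at the $4B$ positive numbers $q^{-2g}$. By Descartes' rule of signs it is zero. This proves Step 1.

**Step 2. The choice of $s'$.**

Choose a signature $\sigma_2(s,h)$ containing $\sigma_1$. Require it to control the conditions $h\in\hat N$ and $h\equiv1\bmod\pi^r$, and the function
$$\kappa(s,h,r,w)=\operatorname{Prob}_{x,y\in\hat N}\big(\sigma_1(s,h[x,y])=w\big).$$

Put $C_1=Cm^2$, with $C$ as in Proposition 3.2. Let $\sigma_0(s)$ be given by Lemma 2.1(b) for $\sigma_2$. Enlarge it to contain the coordinates of $s$ and to control:

- the conditions that $s\in S(O)$ and that $K$ is a normal subgroup;
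- the volumes of $\hat G$, of $\hat N$ and of $\{Z:j(Z)=j\}$;
- for $0\le g\le2C_1$, the probability $\kappa_g(s,r,b,w)$ that $h=z[x_1,y_1]\cdots[x_g,y_g]$ lies in $\hat N$ and satisfies $\sigma_1(s,h)=w$, where $z\in\hat K$ and $x_i,y_i\in\hat G$ are independent and random.

The variables $r,b,j,w$ lie in $\mathbb Z$ or $k$. So one signature and one bound on $p$ serve for all their values.

By Lemma 2.1(b), the value $\sigma_0(s)$ is attained on $S(W)$ and on $S(O')$. Comparing both rings with $W$, it is enough to prove the isomorphism when $O=W$ and $\sigma_0(s)=\sigma_0(s')$. Assume this from now on, and fix $r$ and $b$. Note that $|G|=|G'|$ and $|N|=|N'|$.

**Step 3. Transport of the projectors.**

By Step 1, we can write $E_j(h)=F_j(\sigma_1(s,h))$ for a bounded function $F_j$ on a countable set. For each $h'\in\hat N'$ there is $h\in\hat N$ with $\sigma_2(s,h)=\sigma_2(s',h')$. Call such an $h$ a partner of $h'$. We may therefore define
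$$f_j(h')=F_j(\sigma_1(s',h'))\qquad(h'\in\hat N').$$

On any compact group, the operator $(\mathcal Tf)(h)=\iint f(h[x,y])\,dx\,dy$ acts on the $\theta$-isotypic part of $L^2$ by the scalar $\theta(1)^{-2}$. If $h$ is a partner of $h'$, then
$$(\mathcal Tf_j)(h')=\sum_wF_j(w)\kappa(s',h',r,w)=\sum_wF_j(w)\kappa(s,h,r,w)=(\mathcal TE_j)(h).$$
The right side equals $q^{-2j}E_j(h)=q^{-2j}f_j(h')$. So $\mathcal Tf_j=q^{-2j}f_j$.

Moreover, $\sum_jf_j(h')=\sum_jE_j(h)$ equals $|N'|$ if $h'\equiv1\bmod\pi^r$, and equals $0$ otherwise. So $\sum_jf_j$ is the regular character of $N'$. A decomposition into eigenvectors with distinct eigenvalues is unique. Hence all irreducible degrees of $N'$ are powers of $q$, and
$$E_j'=f_j=F_j\circ\sigma_1(s',\cdot). \tag{3}$$

**Step 4. The whole group.**

Let $\operatorname{Irr}_jG$ be the set of irreducible characters of $G$ whose constituents on $N$ have degree $q^j$. Extend $E_j$ by zero to $G$. Since $E_j$ is $G$-invariant, Frobenius reciprocity gives
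$$[G:N]\,E_j=\operatorname{Ind}_N^GE_j=\sum_{\chi\in\operatorname{Irr}_jG}\chi(1)\chi .$$
Average this identity over the random element $z[x_1,y_1]\cdots[x_g,y_g]$ of Step 2. The result is
$$\sum_{\chi\in\operatorname{Irr}_jG,\ K\subset\ker\chi}\chi(1)^{2-2g}=[G:N]\sum_wF_j(w)\,\kappa_g(s,r,b,w).$$
By (3), the same formula holds for $G'$, with the same $F_j$.

Consider the positive measure
$$\nu_j=\sum_{\chi\in\operatorname{Irr}_jG,\ K\subset\ker\chi}\chi(1)^2\,\delta_{\chi(1)^{-2}}$$
on $\mathbb R$, and its analogue $\nu'_j$. We have shown that their moments of orders $0,\dots,2C_1$ agree.

For $\chi\in\operatorname{Irr}_jG$ we have $1\le\chi(1)/q^j\le[G:N]<q^{m^2}$. By Proposition 3.2, $\nu_j$ has at most $C_1$ atoms $t_i$. The nonnegative polynomial $\prod_i(T-t_i)^2$ has integral zero for $\nu_j$, hence also for $\nu'_j$. So $\nu_j'$ is supported on the $t_i$, and the Vandermonde determinant gives $\nu_j=\nu_j'$.

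This holds for all $j$. Therefore $G/K$ and $G'/K'$ have the same character degrees with the same multiplicities. ∎

## 5. Proofs of Theorems A and B

**Theorem A(1).** After inverting an integer $D$, the scheme $\mathbf G$ is a smooth closed subgroup scheme of some $\mathrm{GL}_m$. Apply Theorem 4.1 with $S=\operatorname{Spec}\mathbb Z[1/D]$ and $K=1$.

**Theorem A(2).** It suffices to treat partitions with exactly $n$ parts, written $1\le\lambda_1\le\dots\le\lambda_n$. Let $A=\mathbb Z[s_1,\dots,s_{n-1}]$. Let $\Lambda\subset M_n(A)$ be the subalgebra with basis
$$\epsilon_{ij}=e_{ij}\quad(i\le j),\qquad \epsilon_{ij}=s_j\cdots s_{i-1}e_{ij}\quad(i>j),$$
where the $e_{ij}$ are the matrix units. Its unit group scheme $\mathbf G$ is smooth over $A$. The regular representation embeds it as a closed subgroup of $\mathrm{GL}_{n^2}$.

Suppose that $\operatorname{ord}s_i=\lambda_{i+1}-\lambda_i$ for all $i$. Then $\Lambda_s$ is the ring of matrices in $M_n(O)$ preserving $\bigoplus_i\pi^{\lambda_i}O$. Hence
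$$\operatorname{End}\Big(\bigoplus_iO_{\lambda_i}\Big)=\Lambda_s/I,\qquad I=\bigoplus_{i,j}\pi^{\min(\lambda_i,\lambda_j)}O\,\epsilon_{ij}.$$
Thus $G_\lambda(O)=G/K$, where $r=\lambda_n$, the $u_{ij}(h)$ are the coordinates of $h-1$, and $b_{ij}=\min(\lambda_i,\lambda_j)$. The point $s'$ of Theorem 4.1 has the same valuations as $s$. So $G'/K'=G_\lambda(O')$.

**Theorem A(3).** A reductive group scheme over $O$ is determined by its special fibre [SGA3, XXIV, 1.21]. That fibre is the twist of a split group $\mathbf G_0$ by a pinned automorphism of some finite order $e$. In bounded dimension there are finitely many such pairs up to isomorphism. Fix one.

Let $S=\mathrm{GL}_e/(\mathbb Z/e)$, where $\mathbb Z/e$ is embedded by permutation matrices. This scheme is smooth and affine over $\mathbb Z$. Twist $\mathbf G_0$ by the torsor $\mathrm{GL}_e\to S$. The resulting group is smooth over $S$. It is linear, because it embeds in the Weil restriction of $\mathbf G_0$ along this finite étale cover.

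By Lang's theorem, the given special fibre occurs at some point of $S(k)$. Lift that point to $s\in S(O)$. The point $s'$ of Theorem 4.1 has the same reduction, and the assertion follows.

**Theorem B.** For large $p$, the number of irreducible characters of $\mathbf G(O)$ of a given degree is the supremum over $r$ of the corresponding numbers for $\mathbf G(O_r)$. So Theorem A gives $\zeta_{\mathbf G(O)}=\zeta_{\mathbf G(W)}$.

If the Lie algebra is perfect, then $\mathbf G(W)$ is a compact $p$-adic analytic group whose open subgroups have finite abelianisation. For odd $p$, the zeta function of such a group is virtually rational [J]. This proves (1).

For (2), equations (3) and (1) give $E'_j(1)=E_j(1)=|N|\operatorname{vol}\{Z:j(Z)=j\}$. The right side is the same over both rings by Step 2. The left side is $q^{2j}$ times the number of irreducible characters of $N'$ of degree $q^j$. ∎

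## 6. The counterexample

The notation in this section is independent of Sections 3–5. Let $q$ be odd. Put $R=W/p^2$ and $R'=k[t]/t^2$. Let $\Pi_g$ be the fundamental group of a closed orientable surface of genus $g$.

Let $Y$ be a scheme of finite type over $\mathbb Z$. The lifts of a point $y\in Y(k)$ to $R'$ form the tangent space $T_yY_k$. Its lifts to $R$ form either a torsor under that space or the empty set. Call $Y$ *obstructed* if some $k$-point does not lift to $R$. Then
$$|Y(R)|\le|Y(R')|,\quad\text{with strict inequality exactly when $Y$ is obstructed.} \tag{4}$$

We construct an obstructed scheme of surface group representations. We then show that its point counts are determined by the characters of $G_\lambda$ of small degree.

### 6.1. Representations that do not lift

Put $l=2p+3$. Given integers $n_0,\dots,n_l$, the group $\mathbf L=\prod_{i=0}^l\mathrm{GL}_{n_i}$ acts on the mutually dual modules
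$$\mathfrak v=\bigoplus_{i=1}^l\operatorname{Hom}(\mathbb Z^{n_0},\mathbb Z^{n_i}),\qquad
\mathfrak v^*=\bigoplus_{i=1}^l\operatorname{Hom}(\mathbb Z^{n_i},\mathbb Z^{n_0}).$$
Points of $\mathfrak v^*$ are representations of the star quiver with arrows $i\to0$. We use a classical configuration of vectors that forces $p=0$.

**Lemma 6.1.** For suitable $n_i$ there are $\xi\in\mathfrak v^*(k)$ and elements $x_1,\dots,x_g\in\mathbf L(k)$ fixing $\xi$, such that no lifts to $R$ satisfy $\tilde x_j\tilde\xi=\tilde\xi$ for all $j$.

*Proof.* Let $v_1,\dots,v_l$ list the following vectors of $k^{p+1}$: the basis vectors $e_i$, their sum $u$, and the vectors $f_i=u-e_i$.

For $I\subset[l]=\{1,\dots,l\}$, define a quiver representation $T_I$. It has $\operatorname{span}(v_i:i\in I)$ at vertex $0$, the line $kv_i$ at each vertex $i\in I$, and zero elsewhere. Its maps are the inclusions. Let $\xi=\bigoplus_IT_I$, and let the $x_j$ list all automorphisms of $\xi$.

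Suppose that lifts exist. Then the image of $\operatorname{End}\tilde\xi\to\operatorname{End}\xi$ contains all units. It contains the projections $\varepsilon_I$ onto the $T_I$, because $1-2\varepsilon_I$ is a unit. It also contains the inclusions $T_I\to T_{[l]}$ for $I\ne[l]$, because they are nilpotent.

The kernel of this ring map has square zero, so the orthogonal idempotents $\varepsilon_I$ lift. We obtain $\tilde\xi=\bigoplus\tilde T_I$, together with lifts $\tilde T_I\to\tilde T_{[l]}$ of the inclusions. Thus there are lifts $\tilde v_i\in R^{p+1}$ such that, for each $I$, the vectors $\tilde v_i$ with $i\in I$ lie in a direct summand of rank $\dim\operatorname{span}(v_i:i\in I)$.

Rescale the $\tilde e_i$ so that $\tilde u=\sum\tilde e_i$. Then $\tilde f_i$ lies in both $R\tilde u+R\tilde e_i$ and $\sum_{j\ne i}R\tilde e_j$. So it is a unit multiple of $\tilde u-\tilde e_i$.

Since $\sum f_i=0$, the vectors $\tilde f_i$ lie in a proper summand and have determinant zero. But the vectors $\tilde u-\tilde e_i$ have determinant $\pm p$ in the basis $(\tilde e_i)$, and $p\neq0$ in $R$. ∎

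Let $\mathbf P=\mathbf L\ltimes\mathfrak v$.

**Lemma 6.2.** There are $a_j,b_j\in\mathbf P(k)$ with $\prod_{j=1}^g[a_j,b_j]=1$ such that $\prod_j[\tilde a_j,\tilde b_j]\notin\mathbf L(R)$ for all lifts to $\mathbf P(R)$.

*Proof.* Fix lifts $\hat\xi$ and $\hat x_j$, and write $\hat x_j^{-1}\hat\xi-\hat\xi=p\eta_j$. Let $\mathfrak l=\operatorname{Lie}\mathbf L_k$. By Lemma 6.1, the tuple $(\eta_j)$ is not in the image of the linear map
$$\mathfrak v^*(k)\oplus\mathfrak l^g\to\mathfrak v^*(k)^g,\qquad(\delta,(y_j))\mapsto\big((x_j^{-1}-1)\delta+y_j\xi\big)_j .$$
By duality there are $c_j\in\mathfrak v(k)$ with
$$\sum_j(x_j-1)c_j=0,\qquad\langle\xi,\mathfrak l\,c_j\rangle=0,\qquad\sum_j\langle\eta_j,c_j\rangle\ne0.$$
Take $a_j=x_j$ and $b_j=c_j$. The first identity says that $\prod[a_j,b_j]=1$.

The kernel of $\mathbf P(R)\to\mathbf P(k)$ is $\mathfrak l\oplus\mathfrak v(k)$. Define $\phi(y,v)=\langle\xi,v\rangle$ on it. This functional is invariant under the $a_j$. By the second identity, it is also invariant under the $b_j$. So $\phi(\prod[\tilde a_j,\tilde b_j])$ does not depend on the lifts.

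For the lifts $\hat x_j$ and $\hat c_j\in\mathfrak v(R)$, the product is $\sum(\hat x_j-1)\hat c_j$. On it, $\phi$ takes the value $\sum\langle\eta_j,c_j\rangle\ne0$. Since $\phi$ vanishes on $\mathfrak l$, the lemma follows. ∎

**Lemma 6.3.** For some $n$ there are $\rho:\Pi_{2g}\to\mathrm{GL}_n(k)$ and $X\in M_n(k)$ commuting with $\rho$, such that $(\rho,X)$ does not lift to a commuting pair over $R$.

*Proof.* Let $J[a,b]$ be the graded $\mathbb Z[X]$-module $\mathbb Z[X]/X^{b-a+1}$, with generator in degree $a$ and $\deg X=1$. Put
$$V=V_+\oplus V_-,\qquad V_+=\bigoplus_{i=1}^lJ[-i,i]^{n_i},\qquad V_-=J[0,l]^{n_0}.$$
The only nonzero degree-zero maps between distinct modules in this list are the multiples of the natural maps $J[0,l]\to J[-i,i]$. So the group scheme of graded automorphisms of $V$ is $\mathbf P$. Let $\iota$ act as $\pm1$ on $V_\pm$.

Present $\Pi_{2g}$ by generators $A_j,B_j,A'_j,B'_j$ and the relation
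$$\prod_j[A_j,B_j]=\prod_j[A_j',B_j'].$$
Let $\rho$ send these generators to $a_j,\ b_j,\ \iota a_j\iota,\ \iota b_j\iota$, acting on $V\otimes k$.

Suppose that $(\rho,X)$ lifts. Relative to fixed homogeneous lifts of the matrices, the lifting conditions form a system of affine linear equations over $k$. This system respects the grading. Taking homogeneous components gives a lift with $\tilde\rho$ of degree $0$ and $\tilde X$ of degree $1$.

Such graded lifts form an affine space over $k$, so their number is odd. Hence the involution
$$(\tilde A,\tilde B,\tilde A',\tilde B',\tilde X)\mapsto(\iota\tilde A'\iota,\ \iota\tilde B'\iota,\ \iota\tilde A\iota,\ \iota\tilde B\iota,\ \iota\tilde X\iota)$$
has a fixed point. For this lift, $\tilde X$ preserves $V_+\otimes R$ and $V_-\otimes R$, and $\prod[\tilde A_j,\tilde B_j]$ commutes with $\iota$.

On $V_+\otimes R$, the map $\tilde X^{2i+1}$ from degree $-i$ to degree $i+1$ is onto, because it is onto modulo $p$. So the generators of $J[-i,i]^{n_i}\otimes k$ lift to its kernel. The generators of $V_-$ are killed by $\tilde X^{l+1}$ for degree reasons. These generators define a graded isomorphism from $(V\otimes R,X)$ to $(V\otimes R,\tilde X)$. It commutes with $\iota$ and is the identity modulo $p$.

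Conjugating by this isomorphism, we may assume that $\tilde X=X$. Then $\tilde A_j,\tilde B_j\in\mathbf P(R)$. Their product of commutators commutes with $\iota$, so it lies in $\mathbf L(R)$. This contradicts Lemma 6.2. ∎

### 6.2. A group scheme of Heisenberg type

Let $\mathbf B_n$ be the group scheme of tuples $(a,b,c,d)$, with $a,d\in\mathrm{GL}_n$ and $b,c\in M_n$, under the law
$$(a,b,c,d)(a',b',c',d')=(aa',\ ab'+bd',\ ca'+dc',\ dd').$$
A direct check shows that
$$\beta\big((a,b,c,d),(a',b',c',d')\big)=\operatorname{tr}\big((dd')^{-1}cb'\big)$$
is a $2$-cocycle. Let $\mathbf H_n$ be the corresponding central extension of $\mathbf B_n$ by $\mathbb G_a$.

**Proposition 6.4.** With $n$ as in Lemma 6.3, $\mathbb C[\mathbf H_{2n}(R)]\not\cong\mathbb C[\mathbf H_{2n}(R')]$.

*Proof.* Put $h=2g$ and $\Pi=\Pi_h$. Let $A$ be $R$ or $R'$. We have $\mathbf B_n(A)=\mathrm{GL}_n(A)^2\ltimes\mathfrak w$, where $\mathfrak w=M_n(A)^2$.

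The number of lifts of a homomorphism $(\rho_1,\rho_2):\Pi\to\mathrm{GL}_n(A)^2$ to $\mathbf B_n(A)$ is
$$|Z^1(\Pi,\mathfrak w)|=|\mathfrak w|^{2h-1}\,|H^2(\Pi,\mathfrak w)|=|\mathfrak w|^{2h-1}\,|\mathfrak w^\Pi|.$$
The last equality uses Poincaré duality and the self-duality of $\mathfrak w$ under the trace pairing. Therefore
$$|\operatorname{Hom}(\Pi,\mathbf B_n(A))|=|\mathfrak w|^{2h-1}\,|Y(A)|.$$
Here $Y$ is the scheme of tuples $(\rho_1,\rho_2,X_1,X_2)$, where $X_1:\rho_1\to\rho_2$ and $X_2:\rho_2\to\rho_1$ are intertwiners.

The point $(\rho,\rho,1,X)$ of $Y$ does not lift, since a lift would give the lift $(\tilde\rho_1,\tilde X_2\tilde X_1)$ of $(\rho,X)$. Applying (4) twice, we see that $\operatorname{Hom}(\Pi,\mathbf B_n)$ is obstructed. Choose $\tau:\Pi\to\mathbf B_n(k)$ that does not lift.

Let $\tau^-$ be the composite of $\tau$ with the automorphism $c\mapsto-c$. The cocycle $\beta$ vanishes identically on the image of the block sum $\tau\oplus\tau^-$. So this sum defines a homomorphism $\Pi\to\mathbf H_{2n}(k)$.

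Suppose that this homomorphism lifts to $R$. In the resulting lift of $\tau\oplus\tau^-$, the off-diagonal blocks are divisible by $p$, so products of two of them vanish. The first diagonal blocks would then give a lift of $\tau$, which is impossible.

Thus $\operatorname{Hom}(\Pi,\mathbf H_{2n})$ is obstructed. By (4), it has different numbers of points over $R$ and $R'$. The proposition follows from Frobenius's formula
$$|\operatorname{Hom}(\Pi,H)|=|H|^{2h-1}\sum_{\chi\in\operatorname{Irr}H}\chi(1)^{2-2h}.\qquad∎$$

### 6.3. The small characters of $G_\lambda$

**Proposition 6.5.** Fix $n$ and $q$. Let $N$ be sufficiently large in terms of $n$ and $q$, and let $\lambda=(6^N,4^n,2^n)$. For every $O$, the irreducible degrees of $G_\lambda(O)$ below $q^{N-1}-1$ are exactly the irreducible degrees of $\mathbf H_n(O_2)$, with all multiplicities multiplied by $q(q-1)$.

*Proof.* Assume $N\ge\max(n,3)$. Put $\varpi=\pi^2$, and
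$$M_1=O_2^n,\qquad M_2=O_4^n,\qquad M_3=O_6^N.$$
Write elements of $G=\operatorname{Aut}(M_1\oplus M_2\oplus M_3)$ as block matrices $x=(x_{ij})$. Row $i$ is read modulo $\varpi^i$, and $x_{ij}$ is divisible by $\varpi^{i-j}$ for $i>j$. Define
$$\gamma(x)=(x_{11},\,x_{12},\,x_{21}/\varpi,\,x_{22})\bmod\varpi,\qquad
D(x)=\begin{pmatrix}x_{22}&x_{23}\\x_{32}&x_{33}\end{pmatrix}\bmod\varpi^2 .$$

Then $\gamma:G\to\mathbf B_n(O_2)$ is a homomorphism. If $\gamma(x)=(a,b,c,d)$ and $\gamma(x')=(a',b',c',d')$, then
$$D(xx')=D(x)D(x')+\varpi\begin{pmatrix}cb'&*\\0&0\end{pmatrix}.$$
The matrices $D(x)$ are block upper triangular modulo $\varpi$. Hence
$$\det D(xx')=\det D(x)\,\det D(x')\,\big(1+\varpi\beta(\gamma(x),\gamma(x'))\big).$$

So $\Phi=(\gamma,\det D)$ is a homomorphism to the central extension $Q$ of $\mathbf B_n(O_2)$ by $O_4^\times$ with cocycle $1+\varpi\beta$. It is onto, because $x_{33}$ can be chosen freely.

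The group $Q$ is the central product of $\mathbf H_n(O_2)$ and $O_4^\times$ over $O_2\cong1+\varpi O_4$. Each character of $1+\varpi O_4$ has $q(q-1)$ extensions to $O_4^\times$. So the degrees of $Q$ are those of $\mathbf H_n(O_2)$, each repeated $q(q-1)$ times.

Let $K$ be the normal closure of $\mathrm{SL}(M_3)$ in $G$. We claim that $K=\ker\Phi$. Clearly $K\subset\ker\Phi$.

Taking commutators with $\mathrm{SL}(M_3)$ shows that $K$ contains all block elementary matrices in positions $(i,3)$ and $(3,i)$, for $i=1,2$. Let $u:M_3\to M_i$ and $v:M_i\to M_3$ be homomorphisms. Block elimination in
$$\begin{pmatrix}1&u\\0&1\end{pmatrix}\begin{pmatrix}1&0\\v&1\end{pmatrix}=\begin{pmatrix}1+uv&u\\v&1\end{pmatrix}$$
shows that
$$\operatorname{diag}\big(1+uv,\ (1+vu)^{-1}\big)\in K\quad\text{on }M_i\oplus M_3. \tag{5}$$

Now let $x\in\ker\Phi$. Modulo $K$, we can clear the off-diagonal blocks in its third row and column. Then $x=\operatorname{diag}(1,\,1+\varpi y,\,x_{33})$.

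For $i=2$, the product $uv$ can be any multiple of $\varpi$ in $\operatorname{End}M_2$. So (5) lets us remove $y$. After this, $\det x_{33}\equiv1\bmod\varpi^2$.

For $i=1$, we can arrange that $uv=0$ and $vu=\varpi^2\alpha\,e_{11}$, for any $\alpha\in O$. So (5) lets us make $\det x_{33}=1$. Hence $x\in K$, which proves the claim.

Finally, a nontrivial representation of $\mathrm{SL}_N(O_6)$ is nontrivial on the column subgroup $O_6^{N-1}$, whose conjugates generate the group. Every nontrivial character of that subgroup has an $\mathrm{SL}_{N-1}(O_6)$-orbit of size at least $q^{N-1}-1$. So all representations of $G$ of smaller degree factor through $Q$.

The order of $Q$ depends only on $n$ and $q$. The proposition therefore holds as soon as $q^{N-1}-1>|Q|$. ∎

**Proof of Theorem C.** By Proposition 6.4, there is $n$ such that $\mathbf H_n(R)$ and $\mathbf H_n(R')$ have different multisets of character degrees. Apply Proposition 6.5 with $O=W$ and with $O=k[[t]]$. ∎

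## References

[AA] A. Aizenbud, N. Avni, *Representation growth and rational singularities of the moduli space of local systems*, Invent. Math. 204 (2016).

[AKOV1] N. Avni, B. Klopsch, U. Onn, C. Voll, *Arithmetic groups, base change, and representation growth*, Geom. Funct. Anal. 26 (2016).

[AKOV2] N. Avni, B. Klopsch, U. Onn, C. Voll, *Similarity classes of integral p-adic matrices and representation zeta functions of groups of type A₂*, Proc. London Math. Soc. 112 (2016).

[CGH] R. Cluckers, J. Gordon, I. Halupczok, *Integrability of oscillatory functions on local fields: transfer principles*, Duke Math. J. 163 (2014).

[CL] R. Cluckers, F. Loeser, *Constructible exponential functions, motivic Fourier transform and transfer principle*, Ann. of Math. 171 (2010).

[DL] P. Deligne, G. Lusztig, *Representations of reductive groups over finite fields*, Ann. of Math. 103 (1976).

[GLS] D. Gorenstein, R. Lyons, R. Solomon, *The Classification of the Finite Simple Groups, Number 3*, AMS, 1998.

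[GS1] J. González-Sánchez, *On p-saturable groups*, J. Algebra 315 (2007).

[GS2] J. González-Sánchez, *Kirillov's orbit method for p-groups and pro-p groups*, Comm. Algebra 37 (2009).

[H] I. Hadas, *Spectral equivalence of smooth group schemes over principal ideal local rings*, J. Algebra (2024); arXiv:2207.05830.

[HS] M. Hassain, P. Singla, *Representation growth of compact special linear groups of degree two*, Adv. Math. 396 (2022).

[I] I. M. Isaacs, *Character Theory of Finite Groups*, Academic Press, 1976.

[J] A. Jaikin-Zapirain, *Zeta function of representations of compact p-adic analytic groups*, J. Amer. Math. Soc. 19 (2006).

[On] U. Onn, *Representations of automorphism groups of finite 𝔬-modules of rank two*, Adv. Math. 219 (2008).

[OPS] U. Onn, A. Prasad, P. Singla, *Representation zeta functions of groups of type A₂ in positive characteristic*, arXiv:2308.07073.

[P] J. Pas, *Uniform p-adic cell decomposition and local zeta functions*, J. Reine Angew. Math. 399 (1989).

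[SGA3] M. Demazure, A. Grothendieck, *Schémas en groupes*, Lecture Notes in Math. 151–153.

[Si] P. Singla, *On representations of general linear groups over principal ideal local rings of length two*, J. Algebra 324 (2010).

[St] A. Stasinski, *Reductive group schemes, the Greenberg functor, and associated algebraic groups*, J. Pure Appl. Algebra 216 (2012).

[SV] A. Stasinski, A. Vera-Gajardo, *Representations of reductive groups over finite local rings of length two*, J. Algebra 525 (2019).

[SZ] A. Stasinski, M. Zordan, *Rationality of representation zeta functions of compact p-adic analytic groups*, arXiv:2007.10694.
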